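\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{indentfirst}
\usepackage{enumerate}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem{ques}[thm]{Question}
\newtheorem{defin}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\chsf}{\mathrm{ch}_f^s}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{List Coloring the Union of Two Graphs:\\ The Erd\H{o}s--Rubin--Taylor Bound Holds up to a Constant Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
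We bound the list chromatic number of the union of two graphs. A question going back to Erd\H{o}s, Rubin, and Taylor in 1979 asks whether $\chi_\ell(G \cup H) \leq \chi_\ell(G)\chi_\ell(H)$. The best general bound has been exponential in $\min\{\chi_\ell(G),\chi_\ell(H)\}$. We prove the inequality up to an absolute constant factor, and up to a factor of $2+o(1)$ as $\chi_\ell(H)/\chi_\ell(G) \to \infty$. More generally, we show that every $k$-choosable graph is $(N,m)$-choosable whenever $N \geq \max\{(1+\eps)(2k-1)m,\, C_\eps k^2\}$. This lowers the upper bound on the strong fractional choice number of a $k$-choosable graph from $2^{(1+o(1))k}$ to $O(k^2)$, and it bounds the list chromatic number of a Cartesian product by a polynomial in those of its factors. The proof combines a count of bad colorings with a second variation argument.
\end{abstract}

\section{Introduction}\label{intro}

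Every graph considered here is finite and simple, and terms that we leave undefined can be found in West~\cite{W01}. We let $\N$ be the set of positive integers, $[k]=\{1,\dots,k\}$, and $t_+=\max\{t,0\}$. The neighborhood of a vertex $v$ in $G$ is $N_G(v)$, and the subgraph induced by $S$ is $G[S]$. The Euclidean norm is $\|\cdot\|$, and the $\ell_1$-norm is $\|\cdot\|_1$. A function of one real variable acts on a vector coordinate by coordinate. The constants $C_0,\dots,C_3$, and those hidden by $O(\cdot)$, are absolute.

\subsection{List Coloring Unions and Cartesian Products}

List coloring is due to Vizing~\cite{V76} and to Erd\H{o}s, Rubin, and Taylor~\cite{ET79}. A \emph{list assignment} $L$ for $G$ gives each vertex $v$ a finite set $L(v)$ of colors, and it is a \emph{$k$-assignment} when all of these sets have size $k$. The graph $G$ is \emph{$k$-choosable} if for every $k$-assignment $L$ it has a proper coloring that takes the color of each $v$ from $L(v)$. The least such $k$ is the \emph{list chromatic number} $\chi_\ell(G)$.

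The \emph{union} $G\cup H$ of two graphs on a common vertex set has edge set $E(G)\cup E(H)$. Coloring with ordered pairs shows that $\chi(G\cup H)\leq\chi(G)\chi(H)$, but this argument is not available for arbitrary lists. One much studied union is the Cartesian product $G\square H$, whose edges split into disjoint copies of $G$ and disjoint copies of $H$. Borowiecki, Jendrol, Kr\'al, and Mi\v{s}kuf~\cite{BJ06} proved that $\chi_\ell(G\square H)\leq \col(G)+\chi_\ell(H)-1$, where the \emph{coloring number} $\col(G)$ is one more than the degeneracy of $G$. The coloring number is in turn controlled by a theorem of Alon.

\begin{thm}[\cite{A00}] \label{thm: alon}
There is a constant $C_0\geq 1$ such that, for each $k \in \N$, every $k$-choosable graph has average degree at most $\frac12\exp(C_0k)$.
\end{thm}

Saxton and Thomason~\cite{ST15} sharpened this to $2^{(1+o(1))k}$, which complete bipartite graphs attain. So bounds that pass through the coloring number are exponential in the list chromatic number.

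Kaul, Marciaga, and Mudrock~\cite{KMM25} showed that $\chi_\ell(K_n\square K_{a,b})=n+a$ exactly when $b\geq ((n+a-1)!/(a-1)!)^a$. Their method, which builds on~\cite{KM19}, is to count \emph{bad colorings}. They compare the number of ways to color the small side of the graph with the number of these colorings that one piece of the large side can block. A count of this kind also appears in Subsection~\ref{tools}.

\subsection{Multiple List Coloring and the Strong Fractional Choice Number}

An \emph{$L$-multicoloring} of $G$ is a choice of sets $f(v)\subseteq L(v)$ such that adjacent vertices receive disjoint sets. We call $G$ \emph{$(N,m)$-choosable} if every $N$-assignment $L$ admits an $L$-multicoloring in which all sets have size $m$. This notion also comes from~\cite{ET79}. It is tied to unions by the following fact, which one proves by multicoloring $G$ and using the chosen sets as lists for $H$.

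\begin{obs}[\cite{ET79}] \label{obs: compose}
If $G$ is $(N,m)$-choosable and $H$ is $m$-choosable, then $G\cup H$ is $N$-choosable.
\end{obs}

Erd\H{o}s, Rubin, and Taylor asked, in particular, whether every $k$-choosable graph is $(km,m)$-choosable. Tuza and Voigt~\cite{TV96} proved this for $k=2$. Alon, Tuza, and Voigt~\cite{ATV97} showed that each graph is $(N,m)$-choosable for some $N$ and $m$ whose ratio is its fractional chromatic number, but their $m$ depends on the order of the graph. Dvo\v{r}\'ak, Hu, and Sereni~\cite{DHS19} found counterexamples for all $k\geq4$, and counterexamples for $k=3$ were found recently by Gu and Xu~\cite{GX26} and by Hu and Li~\cite{HL26}.

It remains to understand how far from true the statement is. Zhu's \emph{strong fractional choice number} $\chsf(G)$ is the infimum of those $r$ for which $G$ is $(N,m)$-choosable whenever $N/m\geq r$ (see~\cite{Z17}). The bounds of Gu and Xu leave an exponential gap.

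\begin{thm}[\cite{GX26}] \label{thm: guxu}
As $k\to\infty$,
\[k+\Omega(\sqrt{k})\leq\sup\{\chsf(G):\chi_\ell(G)=k\}\leq 2^{(1+o(1))k}.\]
\end{thm}

\subsection{Motivating Question}

The following question goes back to~\cite{ET79}; see also~\cite[Problem 17.2]{JT95}.

\begin{ques}[\cite{ET79,JT95}] \label{ques: union}
Is $\chi_\ell(G\cup H)\leq\chi_\ell(G)\chi_\ell(H)$ for all graphs $G$ and $H$?
\end{ques}

Write $a=\chi_\ell(G)$ and $b=\chi_\ell(H)$, where $a\leq b$. The answer is yes for $a\leq2$ by~\cite{TV96}. To our knowledge, the best general bound has been $2^{(1+o(1))a}b$, which follows from Observation~\ref{obs: compose} and Theorem~\ref{thm: guxu}. We show that the proposed inequality is correct up to a constant factor.

\begin{thm} \label{thm: union}
The following statements hold for graphs $G$ and $H$ with $\chi_\ell(G)=a$ and $\chi_\ell(H)=b$.
\begin{enumerate}[i)]
\item There is an absolute constant $C$ such that $\chi_\ell(G\cup H)\leq Cab$.
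\item For each $\eps>0$ there is a constant $C'_\eps$ such that $\chi_\ell(G\cup H)\leq(2+\eps)ab$ whenever $b\geq C'_\eps a$.
\end{enumerate}
\end{thm}

We do not decide whether one can take $C=1$, so the exact form of Question~\ref{ques: union} remains open. No smaller constant is possible, since $K_{2b}$ is the union of a perfect matching and its complement, and the latter is $b$-choosable~\cite{ET79}. Theorem~\ref{thm: union} follows from our main result.

\begin{thm} \label{thm: multi}
For each $\eps>0$ there is a constant $C_\eps$ such that, for all $k,m,N\in\N$ with
\[N\geq\max\{(1+\eps)(2k-1)m,\; C_\eps k^2\},\]
every $k$-choosable graph is $(N,m)$-choosable.
\end{thm}

The graph $K_k$ requires $N\geq km$. So Theorem~\ref{thm: multi} gives the right order of magnitude for all $m\geq k$, and it is within a factor of $2+o(1)$ of the truth as $m/k\to\infty$. Taking $\eps=1$ in Theorem~\ref{thm: multi}, and applying Theorem~\ref{thm: union} to a Cartesian product, replaces both exponential bounds above by polynomial ones.

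\begin{cor} \label{cor: poly}
For all graphs $G$ and $H$, we have $\chsf(G)=O(\chi_\ell(G)^2)$ and $\chi_\ell(G\square H)=O(\chi_\ell(G)\chi_\ell(H))$.
\end{cor}

In Subsection~\ref{tools} we count bad colorings to obtain a layered decomposition of every $k$-choosable graph. In Subsection~\ref{technical} we show how to sort the colors into many classes so that every list is split almost evenly and adjacent vertices in nearby layers never disagree. We combine the two in Subsection~\ref{main}. We have not tried to optimize the constants.

\section{Proof of Theorem~\ref{thm: multi}}

A $1$-choosable graph has no edges, so we assume throughout that $k\geq2$. In an oriented graph, $e=(v,u)$ denotes an arc from $v$ to $u$, and $E^+(v)$ and $E^-(v)$ are the sets of arcs leaving and entering $v$. The two halves of the proof meet in the following definition.

\begin{defin} \label{def: thin}
Let $\Lambda\geq1$. A graph is \emph{$\Lambda$-thin} if it has an orientation, and real numbers $\alpha_e,\beta_e$ for each arc $e$, such that $1\leq\alpha_e\leq\beta_e$ and $\alpha_e\beta_e\leq\Lambda$ for each $e$, and
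\[\sum_{e\in E^+(v)}\exp(-\alpha_e)\leq1\qquad\text{and}\qquad\sum_{e\in E^-(v)}\exp(-\beta_e)\leq1\]
for each vertex $v$.
\end{defin}

Note that subgraphs of $\Lambda$-thin graphs are $\Lambda$-thin.

\subsection{Important Tools} \label{tools}

Suppose $S$ and $Y$ are disjoint sets of vertices of $G$, and $L$ is a $k$-assignment for $G[S\cup Y]$. Let $\mathcal{C}_S$ be the set of all $k^{|S|}$ functions $f$ on $S$ with $f(v)\in L(v)$ for each $v \in S$. In the spirit of~\cite{KMM25,KM19}, we call $f\in\mathcal{C}_S$ \emph{bad for} $y\in Y$ if $L(y)\subseteq f(N_G(y)\cap S)$. Restricting a proper coloring to $S$ gives the following.

\begin{obs} \label{obs: bad}
If $G$ is $k$-choosable, then some $f\in\mathcal{C}_S$ is bad for no vertex of $Y$.
\end{obs}

We use this to limit the number of vertices that have many neighbors in $S$. The lists are drawn at random in two rounds, as in Alon's proof of Theorem~\ref{thm: alon}; see~\cite{ACK21} for related results on unbalanced bipartite graphs.

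\begin{lem} \label{lem: count}
There is a constant $C_1$ with the following property. If $G$ is $k$-choosable, $S\subseteq V(G)$, and $n\geq k$ is an integer, then at most $D_n|S|$ vertices have $n$ or more neighbors in $S$, where
\[D_n=n^{-1/2}\exp\left(\frac{C_1k^2}{\ln n}\right).\]
\end{lem}

\begin{proof}
Let $X$ be the set of vertices with at least $n$ neighbors in $S$. Suppose first that $\ln n\geq C_0k$. Theorem~\ref{thm: alon} applied to $G[X\cup S]$ gives $n|X|\leq\frac12\exp(C_0k)(|X|+|S|)$, and hence $|X|\leq\exp(C_0k)|S|/n$. This suffices, since $C_0k\leq\frac12\ln n+C_0^2k^2/(2\ln n)$ by the AM-GM inequality.

Now suppose $\ln n<C_0k$. Let $t=1$ if $n<(2k)^8$, and let $t=\min\{k,\lfloor\frac12\log_2n\rfloor\}$ otherwise. Let $g=\lceil k/t\rceil$, and take pairwise disjoint sets $A_1,\dots,A_g$ of $3k$ colors each. Independently for each $v\in S$, choose $j\in[g]$ uniformly at random and let $L(v)$ be a uniformly random $k$-subset of $A_j$. Call $y\in X-S$ \emph{exposed} if, for every $j\in[g]$ and every $(t-1)$-subset $Z$ of $A_j$, some neighbor of $y$ in $S$ has its list inside $A_j-Z$.

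We claim that each $y\in X-S$ is exposed with probability at least $3^{-k}$. If $n<(2k)^8$, it is enough that $k$ fixed neighbors of $y$ in $S$ choose distinct values of $j$, which has probability $k!/k^k\geq3^{-k}$. Otherwise, for fixed $j$ and $Z$, each neighbor in $S$ has its list inside $A_j-Z$ with probability
\[\frac1g\prod_{i=0}^{t-2}\frac{2k-i}{3k-i}\geq\frac{1}{g2^t}\geq\frac{1}{k\sqrt n}.\]
There are at most $(3k)^k$ pairs $(j,Z)$. So $y$ fails to be exposed with probability at most $(3k)^k\exp(-\sqrt n/k)\leq\exp(3k^2-16k^3)\leq1/2$, and the claim follows. Fix lists on $S$ for which the set $Y$ of exposed vertices satisfies $|Y|\geq3^{-k}|X-S|$.

If $f\in\mathcal{C}_S$ and $y\in Y$, then $f$ uses at least $t$ colors from each $A_j$ on $N_G(y)\cap S$, and so it uses at least $k$ colors there. Give the vertices of $Y$ independent uniformly random $k$-subsets of $A_1\cup\dots\cup A_g$ as lists. Then $f$ is bad for $y$ with probability at least $\binom{3kg}{k}^{-1}\geq(9g)^{-k}$. The expected number of $f\in\mathcal{C}_S$ that are bad for no vertex of $Y$ is therefore at most $k^{|S|}\exp(-|Y|(9g)^{-k})$. By Observation~\ref{obs: bad} this expectation is at least $1$. Thus $|Y|\leq(9g)^k|S|\ln k$, and
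\[|X|\leq\left(1+(54g)^k\right)|S|.\]

If $n<(2k)^8$, then $\ln(54g)\ln n=O(\ln^2(2k))=O(k)$. Otherwise $\ln n=O(t)$ and $g\leq2k/t$, so again $\ln(54g)\ln n=O(k)$. Hence $|X|\leq\exp(O(k^2/\ln n))|S|$. Since $\ln n\leq C_0^2k^2/\ln n$, enlarging the constant accounts for the factor $n^{-1/2}$.
\end{proof}

For a positive function $w$ on $V(G)$, let $w_n(v)$ be the $n$th largest of the values of $w$ on $N_G(v)$, counted with multiplicity. If $v$ has fewer than $n$ neighbors, let $w_n(v)=0$.

\begin{lem} \label{lem: weights}
There is a constant $C_2\geq1$ such that every $k$-choosable graph $G$ has a function $w\colon V(G)\to(0,\infty)$ satisfying
\begin{equation} \label{eq: weights}
\ln\frac{w_n(v)}{w(v)}\leq\frac{C_2k^2}{\ln n}-\frac{\ln n}{16}\qquad\text{whenever } k\leq n\leq|N_G(v)|.
\end{equation}
\end{lem}

\begin{proof}
For positive $w$ and $\tau\geq0$, we have $w_n(v)>\tau$ exactly when $v$ has at least $n$ neighbors in $\{u:w(u)>\tau\}$. Applying Lemma~\ref{lem: count} and integrating over $\tau$ gives $\sum_vw_n(v)\leq D_n\sum_vw(v)$ for $n\geq k$. Let $n_j=2^jk$, and define
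\[(Tw)(v)=\sum_{j\geq0}\frac{w_{n_j}(v)}{10\,n_j^{1/4}D_{n_j}}.\]
Only finitely many terms are nonzero. The map $T$ is continuous and order preserving, and $\sum_v(Tw)(v)\leq0.7\sum_vw(v)$ because $\sum_{j \geq 0}2^{-j/4}<7$. So the iterates of $w\mapsto1+Tw$, started at the constant function $1$, are nondecreasing and bounded. Their limit $w$ satisfies $w=1+Tw$.

Given $n\geq k$, choose $j$ with $n_j\leq n<2n_j$. Then $n_j\geq\sqrt n$, and
\[\frac{w_n(v)}{w(v)}\leq\frac{w_{n_j}(v)}{w(v)}\leq10\,n_j^{1/4}D_{n_j}\leq10\,n^{-1/8}\exp\left(\frac{2C_1k^2}{\ln n}\right).\]
The result follows since $\ln10\leq(\ln n)/16+4(\ln10)^2/\ln n$.
\end{proof}

\begin{lem} \label{lem: layers}
There is a constant $C_3\geq1$ such that every $k$-choosable graph $G$ has a function $h\colon V(G)\to\Z$ for which the following statements hold.
\begin{enumerate}[i)]
\item Each vertex $v$ has at most $k-1$ neighbors $u$ with $h(u)\geq h(v)+2$.
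\item For each $J\in\N$, the spanning subgraph $G_J$ formed by the edges $uv$ with $|h(u)-h(v)|\leq J$ is $C_3Jk^2$-thin.
\end{enumerate}
\end{lem}

\begin{proof}
Take $w$ from Lemma~\ref{lem: weights}. Let $\Gamma=C_2k^2/\ln k$ and $h(v)=\lfloor(\ln w(v))/\Gamma\rfloor$. For each $v$, list its neighbors in nonincreasing order of $w$, and let $\rho_v(u)$ be the position of $u$ in this list. If $h(u)\geq h(v)+2$, then $\ln(w(u)/w(v))>\Gamma$, so $\rho_v(u)<k$ by~(\ref{eq: weights}). This proves Statement~(i).

Orient each edge of $G_J$ as $e=(v,u)$ in such a way that $n=\rho_v(u)$ is at most $n'=\rho_u(v)$. Let $\alpha_e=1+2\ln n$ and $\beta_e=1+2\ln n'$. Both sums in Definition~\ref{def: thin} are at most $\exp(-1)\sum_{i\geq1}i^{-2}<1$, so it remains to bound $\alpha_e\beta_e$.

If $n\geq k$, apply~(\ref{eq: weights}) at both ends of $e$ and add. The left sides cancel, and we obtain $\ln n\ln n'\leq16C_2k^2$. As $n\geq2$, this gives $\alpha_e\beta_e=O(k^2)$. If $n<k$, then $\alpha_e=O(\ln k)$. In this case either $n'<k$, or~(\ref{eq: weights}) at $u$ gives
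\[\frac{\ln n'}{16}\leq\Gamma+\ln\frac{w(u)}{w(v)}\leq(J+2)\Gamma.\]
Either way $\beta_e=O(Jk^2/\ln k)$, and so $\alpha_e\beta_e=O(Jk^2)$.
\end{proof}

Our plan is now as follows. Suppose the colors can be sorted into classes so that every list has $m$ colors in each of $k$ different classes. Then we may treat the classes as colors and use $k$-choosability. A single sorting need not work for all lists, because the number of vertices is unbounded. We will therefore let each vertex sort its own list and discard a few colors, and ask only that adjacent vertices agree on the colors that both keep. We show that this is possible in a $\Lambda$-thin graph once the lists have size a large constant times $\Lambda$. Lemma~\ref{lem: layers} then handles the remaining edges.

\subsection{Technical Lemmas} \label{technical}

Throughout this subsection $G$ is a $\Lambda$-thin graph, with an orientation and numbers $\alpha_e,\beta_e$ as in Definition~\ref{def: thin}. We first give each pair consisting of a vertex and an index an angle, so that the angles at each vertex are well distributed and adjacent vertices nearly agree.

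\begin{lem} \label{lem: angles}
Let $K,M\in\N$ and $0<\delta\leq1/(100K)$, with $M\geq\delta^{-15}\Lambda$. For each vertex $v$, let $S_v$ be a set of size $M$, and let $\Pi_v$ be an orthogonal projection on $\R^{S_v}$ of rank at most $2\Lambda$. Then there are vectors $x_v=(x_{v,i})_{i \in S_v}$ and sets $Z_v\subseteq S_v$ such that:
\begin{enumerate}[i)]
\item $\|\Pi_v\cos(nx_v)\|^2\leq8K\delta M$ for each $v$ and each $n\in[K]$;
\item $|Z_v|\leq4\sqrt\delta M$ for each $v$;
\item $|x_{u,i}-x_{v,i}|\leq2\sqrt\delta$ whenever $uv\in E(G)$ and $i\in(S_u-Z_u)\cap(S_v-Z_v)$.
\end{enumerate}
\end{lem}

We will prove this by minimizing a potential function. Summing the second variation over a family of deformations is a device from geometry~\cite{LS73}. Keeping more degrees of freedom than constraints is familiar from discrepancy theory~\cite{BF81}, and embedding a graph by its low eigenvectors is standard in spectral partitioning~\cite{LOT14}.

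Assume the hypotheses of Lemma~\ref{lem: angles} until its proof is complete. Components can be treated separately, so we also assume that $G$ is connected. Let $P_e=\alpha_e/\delta^2$ and $Q_e=\beta_e/\delta^2$. Then $1\leq P_e\leq Q_e$ and $P_eQ_e\leq\Lambda\delta^{-4}$. For $p\geq1$ we have $\exp(-p/\delta)\leq\exp(-p)\exp(1-1/\delta)\leq\delta\exp(-p)$, so
\begin{equation} \label{eq: kraft}
\sum_{e\in E^+(v)}\exp(-\delta P_e)\leq\delta\qquad\text{and}\qquad\sum_{e\in E^-(v)}\exp(-\delta Q_e)\leq\delta.
\end{equation}

Our variables are $x_{v,i}\in\R$ and $r_{v,i}\geq0$ for $v\in V(G)$ and $i\in S_v$, together with $y_e\in\R$ for each arc $e$. For $e=(v,u)$ and $i\in S_v$, let $d_{e,i}=x_{v,i}-x_{u,i}$ if $i\in S_u$, and let $d_{e,i}=0$ otherwise. Define
\begin{align*}
\kappa_{e,i}&=\cosh(P_ed_{e,i})\exp\bigl(-P_e(r_{v,i}+y_e+\delta)\bigr),\\
A_v&=\frac1M\sum_{i\in S_v}\Bigl(r_{v,i}+\sum_{e\in E^+(v)}\kappa_{e,i}\Bigr)+\sum_{e\in E^-(v)}\exp\bigl(Q_e(y_e-\delta)\bigr),\\
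B_v&=\frac1{2KM}\sum_{n=1}^K\|\Pi_v\cos(nx_v)\|^2,
\end{align*}
and let $F_v=A_v+B_v$. Informally, $B_v$ penalizes poorly distributed angles and $A_v$ penalizes disagreement. Raising $r_{v,i}$ lets $v$ pay to ignore the index $i$, and changing $y_e$ moves cost from one end of $e$ to the other. Our aim is to make every $F_v$ at most $4\delta$.

Each $A_v$ is nonnegative. It is a sum of linear functions and exponentials of affine functions, so it is convex. By~(\ref{eq: kraft}), its value at the origin is at most $2\delta$. We next record what we need about $B_v$ as a function of $x_v$.

\begin{lem} \label{lem: B}
The following statements hold for each vertex $v$.
\begin{enumerate}[i)]
\item We have $0\leq B_v\leq1/2$ and $\|\nabla B_v\|^2\leq2K^2B_v/M$.
\item The second derivative of $B_v$ in a direction $\xi$ has absolute value at most $2K^2\|\xi\|^2/\sqrt M$.
\item We have $\sum_{i\in S_v}\partial_i^2B_v\leq2\Lambda K^2/M-2B_v$.
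\end{enumerate}
\end{lem}

\begin{proof}
Fix $n\in[K]$. Write $c=\cos(nx_v)$, $s=\sin(nx_v)$, and $b_n=\|\Pi_vc\|^2\leq M$. Then $\partial_ib_n=-2ns_i(\Pi_vc)_i$, so $\|\nabla b_n\|\leq2K\sqrt{b_n}$. Statement~(i) follows by summing over $n$ and using the Cauchy--Schwarz inequality. The second derivative of $b_n$ in the direction $\xi$ is
\[2n^2\bigl\|\Pi_v\bigl((s_i\xi_i)_{i \in S_v}\bigr)\bigr\|^2-2n^2\sum_{i}(\Pi_vc)_i\,c_i\,\xi_i^2.\]
Since $|(\Pi_vc)_i|\leq\sqrt M$, its absolute value is at most $4K^2\sqrt M\|\xi\|^2$. This gives Statement~(ii). Its sum over the standard basis vectors $\xi$ is at most $2n^2\tr\Pi_v-2n^2b_n\leq4\Lambda K^2-2b_n$. This gives Statement~(iii).
\end{proof}

Fix an integer $t\geq3$ with $2^t\geq|V(G)|$, and consider the twice continuously differentiable function
\[\Phi=\sum_{v\in V(G)}(F_v-4\delta)_+^t.\]

\begin{lem} \label{lem: minimizer}
The function $\Phi$ attains its global minimum at a point where every $x_{v,i}$ lies in $[0,\pi]$ and every $y_e$ lies in $[-3,3]$.
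\end{lem}

\begin{proof}
At the origin $\Phi\leq|V(G)|2^{-t}\leq1$. At any point where $\Phi\leq1$, we have $A_v\leq2$ for all $v$, and so $\sum_ir_{v,i}\leq2M$. For $e=(v,u)$, the bound on $A_u$ gives $y_e\leq\delta+\ln2$. The bound on $A_v$ and Jensen's inequality give $\exp(-P_e(2+y_e+\delta))\leq2$, so $y_e\geq-2-\delta-\ln2$. Thus $|y_e|\leq3$.

The map $x\mapsto\arccos(\cos x)$ sends $\R$ to $[0,\pi]$, preserves each $\cos(nx)$, and does not increase distances. Applying it to all of the $x_{v,i}$ therefore does not increase $\Phi$. The result follows by compactness.
\end{proof}

Fix such a minimizer, and evaluate all quantities there. Note that it is a minimizer over all real values of the $x_{v,i}$ and $y_e$. For the next two lemmas we suppose, toward a contradiction, that $\Phi>0$. Let
\[\lambda_v=t(F_v-4\delta)_+^{t-1}\qquad\text{and}\qquad\omega_{e,i}=P_e\kappa_{e,i}>0.\]
The derivative of $\kappa_{e,i}$ with respect to $d_{e,i}$ has absolute value at most $\omega_{e,i}$. For $e=(v,u)$, the equation $\partial\Phi/\partial y_e=0$ allows us to define
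\begin{equation} \label{eq: mu}
\mu_e=\frac{\lambda_v}M\sum_{i\in S_v}\omega_{e,i}=\lambda_uQ_e\exp\bigl(Q_e(y_e-\delta)\bigr).
\end{equation}
In particular, $\lambda_v>0$ if and only if $\lambda_u>0$. Since $G$ is connected and $\Phi>0$,
\begin{equation} \label{eq: allbad}
\lambda_v>0\quad\text{and}\quad F_v>4\delta\qquad\text{for every vertex } v.
\end{equation}
The variable $r_{v,i}$ can always be increased, so $\partial\Phi/\partial r_{v,i}\geq0$. This gives
\begin{equation} \label{eq: omega}
\sum_{e\in E^+(v)}\omega_{e,i}\leq1,\qquad\text{and hence}\qquad\sum_{e\in E^+(v)}\mu_e\leq\lambda_v.
\end{equation}

Give $\R^{V(G)}$ the inner product $\langle f,f'\rangle=\sum_v\lambda_vf_vf'_v$. For $e=(v,u)$ write $\Delta_ef=f_v-f_u$, and define the Laplacian $\mathcal L$ by
\[\lambda_v(\mathcal Lf)_v=\sum_{e\in E^+(v)}\mu_eP_e\Delta_ef-\sum_{e\in E^-(v)}\mu_eP_e\Delta_ef.\]
It is self-adjoint, and $\langle f,\mathcal Lf\rangle=\sum_e\mu_eP_e(\Delta_ef)^2$. From an orthonormal basis of eigenvectors, let $\psi^1,\dots,\psi^s$ be those with eigenvalue at most $\delta^4$. Constant vectors have eigenvalue $0$, so $s\geq1$. With $\theta_v=\sum_{a=1}^s(\psi^a_v)^2$, we have
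\begin{equation} \label{eq: low}
\sum_v\lambda_v\theta_v=s\qquad\text{and}\qquad\sum_{a=1}^s\sum_e\mu_eP_e(\Delta_e\psi^a)^2\leq\delta^4s.
\end{equation}
So $\overline A=s^{-1}\sum_v\lambda_v\theta_vA_v$ and $\overline B=s^{-1}\sum_v\lambda_v\theta_vB_v$ are weighted averages. We will show that they are too small for~(\ref{eq: allbad}) to hold. Dots denote derivatives along a straight line through the minimizer.

\begin{lem} \label{lem: second}
We have $\overline B\leq2\delta^4$.
\end{lem}

\begin{proof}
Let $I=\bigcup_vS_v$. To each $g$ in the Euclidean space $\R^{I\times[s]}$ we associate the velocities
\[\dot x_{v,i}=\sum_{a=1}^sg_{i,a}\psi^a_v\qquad(i\in S_v).\]
Let $\nu(g)\in\R^{V(G)}$ be the vector of first derivatives of the functions $F_v$ when only the $x$-variables move, with these velocities. The map $\nu$ is linear. Define two quadratic forms in $g$ by
\begin{align*}
\mathcal H(g)&=\sum_v\lambda_v\ddot B_v,\\
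\mathcal R(g)&=\frac2M\sum_{e=(v,u)}\lambda_vP_e\sum_{i\in S_v}\omega_{e,i}\dot d_{e,i}^{\,2}+3\Lambda\delta^{-8}\langle\nu(g),\nu(g)\rangle.
\end{align*}
Let $\mathcal K$ be the set of $g$ for which $\nu(g)$ is orthogonal to $\psi^1,\dots,\psi^s$. This is a subspace of codimension at most $s$.

We first show that $\mathcal H(g)+\mathcal R(g)\geq0$ for $g\in\mathcal K$. For such $g$, the vector $\nu(g)$ lies in the span of the eigenvectors with eigenvalue greater than $\delta^4$. So there is an $\eta$ with $\mathcal L\eta=\nu(g)$ and $\langle\eta,\mathcal L\eta\rangle\leq\delta^{-4}\langle\nu(g),\nu(g)\rangle$. Move the $x$-variables as above, let $\dot y_e=P_e\Delta_e\eta$, and keep the $r$-variables fixed. By~(\ref{eq: mu}),
\[\lambda_v\dot F_v=\lambda_v\nu(g)_v-\sum_{e\in E^+(v)}\mu_e\dot y_e+\sum_{e\in E^-(v)}\mu_e\dot y_e=\lambda_v\bigl(\nu(g)-\mathcal L\eta\bigr)_v=0\]
for every $v$. Consequently $0\leq\ddot\Phi=\mathcal H(g)+\sum_v\lambda_v\ddot A_v$. Writing $\cosh$ as an average of two exponentials shows that $\ddot\kappa_{e,i}\leq2P_e\omega_{e,i}(\dot d_{e,i}^{\,2}+\dot y_e^2)$. Using~(\ref{eq: mu}) again,
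\[\sum_v\lambda_v\ddot A_v\leq\frac2M\sum_{e=(v,u)}\lambda_vP_e\sum_{i\in S_v}\omega_{e,i}\dot d_{e,i}^{\,2}+\sum_e\mu_e(2P_e+Q_e)\dot y_e^2.\]
Since $(2P_e+Q_e)P_e\leq3\Lambda\delta^{-4}$, the last sum is at most $3\Lambda\delta^{-4}\langle\eta,\mathcal L\eta\rangle$. Thus $\sum_v\lambda_v\ddot A_v\leq\mathcal R(g)$, as required.

Next we bound the traces of the two forms on all of $\R^{I\times[s]}$. Let $g$ be the standard basis vector indexed by $(i,a)$. Then $\dot x_{v,i}=\psi^a_v$ whenever $i\in S_v$, all other $x$-velocities vanish, and $|\dot d_{e,i}|\leq|\Delta_e\psi^a|$. By Lemma~\ref{lem: B}(iii),
\[\tr\mathcal H=\sum_v\lambda_v\theta_v\sum_{i\in S_v}\partial_i^2B_v\leq s\left(\frac{2\Lambda K^2}M-2\overline B\right).\]
For the same $g$, we have $\nu(g)_v=0$ if $i\notin S_v$. If $i\in S_v$, then~(\ref{eq: omega}) and the Cauchy--Schwarz inequality give
\begin{align*}
\nu(g)_v^2&\leq\Bigl(|\partial_iB_v||\psi^a_v|+\frac1M\sum_{e\in E^+(v)}\omega_{e,i}|\Delta_e\psi^a|\Bigr)^2\\
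&\leq2(\partial_iB_v)^2(\psi^a_v)^2+\frac2{M^2}\sum_{e\in E^+(v)}\omega_{e,i}(\Delta_e\psi^a)^2.
\end{align*}
Multiply by $\lambda_v$ and sum over $v$, $i$, and $a$. By Lemma~\ref{lem: B}(i), (\ref{eq: mu}), and~(\ref{eq: low}), the total is at most $(2K^2+2\delta^4)s/M\leq4K^2s/M$. The first term of $\mathcal R$ has trace at most $2\delta^4s$, also by~(\ref{eq: mu}) and~(\ref{eq: low}). Hence
\[\tr\mathcal R\leq s\left(2\delta^4+\frac{12\Lambda K^2}{\delta^8M}\right).\]

Finally, $\sum_v\lambda_v\|\dot x_v\|^2\leq\|g\|^2$ for every $g$, because the $\psi^a$ are orthonormal. As $\mathcal R\geq0$, Lemma~\ref{lem: B}(ii) shows that $\mathcal H+\mathcal R$ is at least $-2K^2/\sqrt M$ on every unit vector. Computing the trace in an orthonormal basis that has at most $s$ vectors outside $\mathcal K$ gives $\tr(\mathcal H+\mathcal R)\geq-2K^2s/\sqrt M$. We combine the three trace bounds with $K\leq1/\delta$ and $M\geq\delta^{-15}\Lambda$ to obtain
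\begin{align*}
2\overline B&\leq\frac{2\Lambda K^2}M+\frac{2K^2}{\sqrt M}+2\delta^4+\frac{12\Lambda K^2}{\delta^8M}\\
&\leq2\delta^{13}+2\delta^{11/2}+2\delta^4+12\delta^5\leq4\delta^4.\qedhere
\end{align*}
\end{proof}

\begin{lem} \label{lem: first}
We have $\overline A\leq3\delta$.
\end{lem}

\begin{proof}
This time let $\dot x_{v,i}=\theta_vx_{v,i}$ and $\dot r_{v,i}=\theta_vr_{v,i}$, and let $\dot y_e=\theta_vy_e$ for $e\in E^+(v)$. Small steps of either sign keep the $r$-variables nonnegative, so
\begin{equation} \label{eq: stationary}
0=\dot\Phi=\sum_v\lambda_v\dot A_v+\sum_v\lambda_v\dot B_v.
\end{equation}
Since $\|x_v\|\leq\pi\sqrt M$, Lemma~\ref{lem: B}(i) gives $|\dot B_v|\leq\pi K\theta_v\sqrt{2B_v}$. By concavity of the square root and Lemma~\ref{lem: second}, the second sum in~(\ref{eq: stationary}) is at least $-2\pi K\delta^2s$.

If every variable in $A_v$ were scaled at rate $\theta_v$, then convexity and the bound at the origin would give $\dot A_v\geq\theta_v(A_v-2\delta)$. The exceptions arise from the arcs $e=(v,u)$. The variables $x_{u,i}$ appear in $A_v$ but have rate $\theta_u$, and $y_e$ appears in $A_u$ but has rate $\theta_v$. By~(\ref{eq: mu}) and Lemma~\ref{lem: minimizer}, these change $\lambda_v\dot A_v$ by at most $\pi\mu_e|\Delta_e\theta|$ and $\lambda_u\dot A_u$ by at most $3\mu_e|\Delta_e\theta|$. Therefore
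\[\sum_v\lambda_v\dot A_v\geq s(\overline A-2\delta)-7\sum_e\mu_e|\Delta_e\theta|.\]
For $e=(v,u)$, let $\gamma_e=(\sum_a(\Delta_e\psi^a)^2)^{1/2}$, so that $|\Delta_e\theta|\leq2\sqrt{\theta_v}\,\gamma_e+\gamma_e^2$. By~(\ref{eq: omega}) and~(\ref{eq: low}), we have $\sum_{e=(v,u)}\mu_e\theta_v\leq s$ and $\sum_e\mu_e\gamma_e^2\leq\delta^4s$. The Cauchy--Schwarz inequality now gives $\sum_e\mu_e|\Delta_e\theta|\leq(2\delta^2+\delta^4)s$. Substituting in~(\ref{eq: stationary}) and using $K\delta\leq1/100$, we find
\[\overline A\leq2\delta+7(2\delta^2+\delta^4)+2\pi K\delta^2\leq3\delta.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem: angles}]
If $\Phi>0$ at the minimizer, then Lemmas~\ref{lem: second} and~\ref{lem: first} give $\overline A+\overline B<4\delta$, which contradicts~(\ref{eq: allbad}). So $F_v\leq4\delta$ for every $v$. Statement~(i) follows from $B_v\leq4\delta$. Let $Z_v$ be the set of $i\in S_v$ with
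\[r_{v,i}+\sum_{e\in E^+(v)}\kappa_{e,i}>\sqrt\delta.\]
Statement~(ii) follows from $A_v\leq4\delta$. Now let $e=(v,u)$ and $i\in S_v-Z_v$. Since $A_u<1$, we have $y_e\leq\delta$. Since $\kappa_{e,i}\leq1/2$ and $\cosh p\geq\frac12\exp|p|$, we have $|d_{e,i}|\leq r_{v,i}+y_e+\delta\leq\sqrt\delta+2\delta\leq2\sqrt\delta$. This proves Statement~(iii).
\end{proof}

\subsubsection{Applying Fej\'er's Kernel}

We now round the angles to signs. We use the classical fact that the Fej\'er means of a periodic function with values in $[-1,1]$ also take values in $[-1,1]$, since Fej\'er's kernel is nonnegative and has mean $1$.

\begin{lem} \label{lem: signs}
Let $0<\eps\leq1$, and let $M\geq(11/\eps)^{240}\Lambda$ be an integer. For each vertex $v$, let $S_v$ be a set of size $M$, and let $U_v$ be a subspace of $\R^{S_v}$ of dimension at most $\Lambda$. Then there are vectors $\sigma_v\in\{-1,0,1\}^{S_v}$ such that:
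\begin{enumerate}[i)]
\item $\sigma_{u,i}\sigma_{v,i}\neq-1$ whenever $uv\in E(G)$ and $i\in S_u\cap S_v$;
\item each $\sigma_v$ has at most $\eps M$ zero entries;
\item $|\sum_i\zeta_i\sigma_{v,i}|\leq\eps M$ for each $\zeta\in U_v$ with entries in $[-1,1]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ be the least even integer that is at least $(10/\eps)^4$, and let $\delta=K^{-4}$. Then $\delta\leq1/(100K)$ and $\delta^{-15}\leq(11/\eps)^{240}$. Let $\Pi_v$ be the orthogonal projection onto the span of $U_v$ and the all-ones vector, and take $x_v$ and $Z_v$ from Lemma~\ref{lem: angles}. For $n\in[K]$,
\begin{equation} \label{eq: fourier}
\frac1M\Bigl|\sum_{i\in S_v}\cos(nx_{v,i})\Bigr|\leq\frac{\|\Pi_v\cos(nx_v)\|}{\sqrt M}\leq3K^{-3/2}.
\end{equation}
The polynomial
\[\phi(x)=\frac4\pi\sum_{\substack{1\leq n<K/2\\ n\text{ odd}}}(-1)^{(n-1)/2}\left(1-\frac{2n}K\right)\frac{\cos(nx)}n\]
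is a Fej\'er mean of the sign of $\cos x$, so $|\phi|\leq1$. Differentiating term by term gives $|\phi'|\leq K$. Both $\phi$ and $1-\phi^2$ are cosine polynomials of degree at most $K$ that are bounded by $1$, so their coefficients have absolute value at most $2$. The constant term of $\phi$ is $0$, and that of $1-\phi^2$ is
\[\frac8{\pi^2}\sum_{n\text{ odd}}\frac{1-(1-2n/K)_+^2}{n^2}\leq\sum_{n\geq1}\frac{\min\{1,4n/K\}}{n^2}\leq\frac2{\sqrt K}\sum_{n\geq1}n^{-3/2}\leq\frac6{\sqrt K}.\]
With $\xi_v=\phi(x_v)$, it follows from~(\ref{eq: fourier}) that
\[\|\Pi_v\xi_v\|\leq6\sqrt{M/K}\qquad\text{and}\qquad\sum_{i\in S_v}(1-\xi_{v,i}^2)\leq12M/\sqrt K.\]

Let $\sigma_{v,i}$ be the sign of $\xi_{v,i}$ if $|\xi_{v,i}|\geq1/2$ and $i\notin Z_v$, and let $\sigma_{v,i}=0$ otherwise. If $uv\in E(G)$ and $\sigma_{u,i}\sigma_{v,i}\neq0$, then $|\xi_{u,i}-\xi_{v,i}|\leq2K\sqrt\delta<1$. This proves Statement~(i). The number of zero entries of $\sigma_v$ is at most $16M/\sqrt K+4M/K^2\leq\eps M$, which is Statement~(ii). For $i\notin Z_v$ we have $(\sigma_{v,i}-\xi_{v,i})^2\leq1-\xi_{v,i}^2$, so $\|\sigma_v-\xi_v\|^2\leq12M/\sqrt K+|Z_v|\leq16M/\sqrt K$. Therefore $\|\Pi_v\sigma_v\|\leq10K^{-1/4}\sqrt M\leq\eps\sqrt M$, and Statement~(iii) follows from the Cauchy--Schwarz inequality.
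\end{proof}

Signs split a list in two. Splitting it into $q$ classes by repeated halving would incur a similar error in each of $\log_2q$ rounds, which is too much for Theorem~\ref{thm: union}(i). Instead, each color receives its class as the winner of a knockout tournament. The early rounds have exponentially many matches, so their errors form a geometric series. Let
\[R(\eps)=(7700/\eps)^{240}.\]

\begin{lem} \label{lem: split}
Let $0<\eps\leq1$, and let $q,N\in\N$ satisfy $q\leq\Lambda$ and $N\geq R(\eps)\Lambda$. Suppose $L$ is a list assignment for $G$ with $|L(v)|\leq N$ for all $v$. Then each $L(v)$ has pairwise disjoint subsets $L_1(v),\dots,L_q(v)$ such that:
\begin{enumerate}[i)]
\item $L_j(u)\cap L_{j'}(v)=\emptyset$ whenever $uv\in E(G)$ and $j\neq j'$;
\item $\sum_{j=1}^q\bigl||L_j(v)|-|L(v)|/q\bigr|\leq\eps N$ for each $v$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend each $L(v)$ to a set $\widehat L(v)$ of size $N$ by adding dummy colors that appear in no other list. Let $\rho=\eps/700$. Take a complete binary tree of depth $D$, where $q2^{-D}\leq\rho$, and label its leaves with the elements of $[q]$ as evenly as possible. Write $\tau^+$ and $\tau^-$ for the children of a node $\tau$.

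Working from the leaves to the root, we define a winner $W_v(c,\tau)\in\{0\}\cup[q]$ for each vertex $v$, color $c\in\widehat L(v)$, and node $\tau$. At a leaf, the winner is the label of the leaf if $c\in L(v)$, and it is $0$ if $c$ is a dummy color. Let $\mathbf e_1,\dots,\mathbf e_q$ be the standard basis of $\R^q$, and let $\mathbf e_0=0$. Once the winners at depth $l$ are defined, set
\[\mathbf p_v^l=\frac1{2^lN}\sum_{c\in\widehat L(v)}\ \sum_{\tau\text{ at depth }l}\mathbf e_{W_v(c,\tau)}.\]
The vector $\mathbf p_v^D$ is within $\ell_1$-distance $\rho$ of the vector with all entries equal to $|L(v)|/(qN)$.

Suppose the winners at depth $l+1$ are defined. Let $S_v$ consist of the $M=2^lN$ pairs $i=(c,\tau)$ with $c\in\widehat L(v)$ and $\tau$ at depth $l$. For such a pair, let
\[\mathbf a_{v,i}=\tfrac12\bigl(\mathbf e_{W_v(c,\tau^+)}+\mathbf e_{W_v(c,\tau^-)}\bigr)\qquad\text{and}\qquad\mathbf b_{v,i}=\tfrac12\bigl(\mathbf e_{W_v(c,\tau^+)}-\mathbf e_{W_v(c,\tau^-)}\bigr).\]
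The subspace $U_v=\{(\mathbf z\cdot\mathbf b_{v,i})_{i\in S_v}:\mathbf z\in\R^q\}$ has dimension at most $q$. Let $\eps_l=\rho2^{-l/240}$. Then $(11/\eps_l)^{240}\Lambda=2^lR(\eps)\Lambda\leq M$, so Lemma~\ref{lem: signs} applies with parameter $\eps_l$. Let $W_v(c,\tau)$ be $W_v(c,\tau^+)$, $W_v(c,\tau^-)$, or $0$ according as $\sigma_{v,i}$ is $1$, $-1$, or $0$. Then
\[M(\mathbf p_v^l-\mathbf p_v^{l+1})=\sum_{i\in S_v}\sigma_{v,i}\mathbf b_{v,i}-\sum_{i:\,\sigma_{v,i}=0}\mathbf a_{v,i}.\]
The second sum has $\ell_1$-norm at most $\eps_lM$ by Lemma~\ref{lem: signs}(ii). So does the first, as we see by taking its inner product with each $\mathbf z\in\{-1,1\}^q$ and using Lemma~\ref{lem: signs}(iii). Hence $\|\mathbf p_v^l-\mathbf p_v^{l+1}\|_1\leq2\eps_l$.

Let $L_j(v)$ be the set of colors whose winner at the root is $j$. It contains no dummy colors, and $|L_j(v)|/N$ is the $j$th entry of $\mathbf p_v^0$. Statement~(ii) follows because $\rho+2\rho\sum_{l\geq0}2^{-l/240}\leq700\rho$. If $uv\in E(G)$ and $c\in L(u)\cap L(v)$, then Lemma~\ref{lem: signs}(i) and induction from the leaves show that $W_u(c,\tau)=W_v(c,\tau)$ whenever both are nonzero. This gives Statement~(i).
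\end{proof}

Some loss of this kind is unavoidable. The examples of Yu and Yu~\cite{YY26} show that even for $q=2$ and bipartite graphs of maximum degree $\Delta$, lists of size $O(\ln\Delta)$ do not always admit such a splitting.

\subsection{Completing the proof of Theorem~\ref{thm: multi}} \label{main}

We first show that in a thin $k$-choosable graph, every vertex can keep almost a $1/k$ fraction of its list.

\begin{lem} \label{lem: thincase}
Suppose $G$ is $k$-choosable and $\Lambda$-thin, where $\Lambda\geq2k$. Let $0<\eps\leq1$, let $N\geq R(\eps^2/4)\Lambda$ be an integer, and let $L$ be a list assignment with $|L(v)|\leq N$ for all $v$. Then $G$ has an $L$-multicoloring $f$ with $|f(v)|\geq(|L(v)|-\eps N)/k$ for all $v$.
\end{lem}

\begin{proof}
Let $\rho=\eps/2$ and $q=\lfloor k/(1-\rho)\rfloor\leq2k$. Apply Lemma~\ref{lem: split} with parameter $\rho^2$. Call $j\in[q]$ \emph{large at} $v$ if $|L_j(v)|\geq(|L(v)|-\rho N)/q$. By Lemma~\ref{lem: split}(ii), the number of indices that are large at $v$ is at least $(1-\rho)q>k-1$, and so it is at least $k$. Since $G$ is $k$-choosable, it has a proper coloring $c$ in which each $c(v)$ is large at $v$. Let $f(v)=L_{c(v)}(v)$. This is an $L$-multicoloring by Lemma~\ref{lem: split}(i), and
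\[|f(v)|\geq\frac{(1-\rho)(|L(v)|-\rho N)_+}{k}\geq\frac{|L(v)|-2\rho N}k.\qedhere\]
\end{proof}

To pass to all $k$-choosable graphs, we slide a window down the layers of Lemma~\ref{lem: layers}, in the manner of Baker's shifting technique~\cite{B94}. We repeat the statement for convenience.

\begin{customthm}{\bf \ref{thm: multi}}
For each $\eps>0$ there is a constant $C_\eps$ such that, for all $k,m,N\in\N$ with
\[N\geq\max\{(1+\eps)(2k-1)m,\; C_\eps k^2\},\]
every $k$-choosable graph is $(N,m)$-choosable.
\end{customthm}

\begin{proof}
We may assume $\eps\leq1$. Let $J=\lceil6/\eps\rceil$, so that $(1-3/J)(1+\eps)\geq1$, and let $C_\eps=C_3J\,R(1/(4J^4))$. Suppose $G$ is $k$-choosable and $L$ is an $N$-assignment for $G$. Take $h$ and $G_J$ from Lemma~\ref{lem: layers}, and let $\Lambda=C_3Jk^2$. Call a neighbor $u$ of $v$ a \emph{high neighbor} of $v$ if $h(u)\geq h(v)+2$. Apply Lemma~\ref{lem: split} to $G_J$ with $q=J$ and parameter $1/J$. We read the subscripts of the resulting sets $L_j(v)$ modulo $J$.

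We hand out colors in steps indexed by integers $t$, in decreasing order of $t$. Step $t$ concerns the set
\[V_t=\{v\in V(G):t<h(v)<t+J\},\]
which is nonempty for only finitely many $t$. For $v\in V_t$, let $L^t(v)$ be obtained from $L_t(v)$ by deleting all colors accepted at earlier steps by high neighbors of $v$. The graph $G[V_t]$ is a subgraph of $G_J$, so it is $k$-choosable and $\Lambda$-thin. Lemma~\ref{lem: thincase} with parameter $1/J^2$ gives an $L^t$-multicoloring $f_t$ of $G[V_t]$ with
\[|f_t(v)|\geq\frac{|L^t(v)|-N/J^2}k.\]
Each $v\in V_t$ accepts the colors of $f_t(v)$ one at a time, but it accepts nothing further once it holds $m$ colors in total.

We check that every vertex $v$ ends with $m$ colors. It takes part in $J-1$ consecutive steps. The corresponding sets $L_t(v)$ are pairwise disjoint, and their total size is at least $(1-2/J)N$ by Lemma~\ref{lem: split}(ii). The high neighbors of $v$ accept at most $(k-1)m$ colors altogether. So the sets $f_t(v)$ are pairwise disjoint, and
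\[\sum_t|f_t(v)|\geq\frac{(1-3/J)N-(k-1)m}k\geq\frac{(2k-1)m-(k-1)m}k=m.\]

Finally, suppose that adjacent vertices $u$ and $v$ accept the same color, at steps $t$ and $t'$ respectively. Since $f_t$ is a multicoloring, $t\neq t'$, and we may assume $t>t'$. If $uv\in E(G_J)$, then $t\equiv t'\pmod J$ by Lemma~\ref{lem: split}(i), so $h(u)\geq t'+J+1\geq h(v)+2$. If $uv\notin E(G_J)$, then $|h(u)-h(v)|>J$ while $h(u)>t'>h(v)-J$, so $h(u)>h(v)+J$. In both cases $u$ is a high neighbor of $v$. Step $t$ precedes step $t'$, so the color does not belong to $L^{t'}(v)$. This contradiction shows that the accepted colors form an $L$-multicoloring of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: union}]
By Theorem~\ref{thm: multi} and Observation~\ref{obs: compose}, for each $\rho>0$,
\[\chi_\ell(G\cup H)\leq\left\lceil\max\{(1+\rho)(2a-1)b,\;C_\rho a^2\}\right\rceil,\]
where $C_\rho$ is the constant in Theorem~\ref{thm: multi}. For Statement~(i), assume by symmetry that $a\leq b$, and take $\rho=1/2$. For Statement~(ii), take $\rho=\eps/2$ and $C'_\eps=C_\rho$. If $b\geq C'_\eps a$, then $C_\rho a^2\leq ab$, so the right side is at most $(1+\rho)(2a-1)b+1\leq(2+\eps)ab$.
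\end{proof}

The factor $2$ comes only from the high neighbors. For example, a regular $k$-choosable graph is $C_0^2k^2$-thin, by Theorem~\ref{thm: alon} with $\alpha_e=\beta_e=C_0k$. So when $G$ is regular, Lemma~\ref{lem: thincase} applies directly, and Theorem~\ref{thm: union}(ii) holds with $1+\eps$ in place of $2+\eps$.

\end{document}
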